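\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\id}{\mathrm{id}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Av}{Av}

\title{Convergence of reductive symmetries and unique factorization
of analytic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study arbitrary germs of complex analytic spaces. We prove that every formal
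action of a reductive group on such a germ is formally conjugate to a convergent
action, and that the automorphism group of the germ has a Levi subgroup. Hauser
and M\"uller obtained such a subgroup in 1989 for germs defined by algebraic
equations. We deduce that a germ which is formally a product is analytically a
product, and that every germ is in a unique way a product of indecomposable
germs. We also extend Saito's criterion for weighted homogeneity to non-isolated
singularities. The proof combines Newton's method with unitary representations
and a division theorem with bounds.
\end{abstract}

\section{Introduction}

This article is about the symmetries of a germ $X$ of complex analytic space.
The germ may be non-reduced and its singularity need not be isolated. We look for
coordinates in which as many symmetries as possible are linear. The model comes
from finite dimension. A linear algebraic group is the semi-direct product of its
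unipotent radical and of a reductive subgroup, called a Levi subgroup, which
contains a conjugate of every reductive subgroup. The group $\Aut X$ is usually
infinite dimensional, but its jets of any given order form an algebraic group.
Choosing Levi subgroups order by order, one obtains a reductive group of
\emph{formal} automorphisms. The question is whether the choices can be made so
that the series converge. We show that they always can.

\subsection{Formal symmetries}

Let $\cO=\C\{x_1,\dots,x_n\}$, with maximal ideal $\m$, and let $\Diff$ be the
group of germs of biholomorphisms of $(\C^n,0)$. We write $j^k$ for the $k$-jet
at the origin, so that $j^1$ is the linear part. Let $X$ have local ring
$\cO_X=\cO/I$ and completion $\widehat X$. Reductive groups are complex algebraic
and may be disconnected. Finite groups, tori and $SL_2(\C)$ are examples. An
action on $X$ or $\widehat X$ is \emph{rational} if the induced representations on
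all the spaces $\cO_X/\m^k\cO_X$ are rational. A \emph{reductive subgroup} of
$\Aut X$ is a reductive group acting faithfully and rationally.

The linear parts of the automorphisms of $X$ form an algebraic group
$j^1\Aut X$, which equals $j^1\Aut\widehat X$. A {\bf Levi subgroup} of $\Aut X$
is a reductive subgroup that $j^1$ maps isomorphically onto a Levi subgroup of
$j^1\Aut X$. M\"uller proved that two reductive subgroups of $\Aut X$ are
conjugate if and only if their linear parts are conjugate in $j^1\Aut X$
(\cite{Mul86}, see also \cite[\S1]{HM89}). Hence only the existence of a Levi
subgroup is at stake.

\subsection{The analytic problem}

By Artin's theorem \cite{Art68}, each formal automorphism of $X$ can be
approximated by convergent ones. The approximations do not satisfy the group
relations. Even for an involution, the equation $\varphi\circ\varphi=\id$
composes the unknown with itself, and Artin's theorem does not apply to it.

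J\"anich \cite{Jan78} and Wall \cite{Wal80} constructed maximal compact or
reductive symmetry groups for finitely determined germs. M\"uller \cite{Mul86}
found Levi subgroups for weighted homogeneous singularities with positive weights
and for isolated complete intersection singularities. Hauser and M\"uller
\cite{HM89} then treated all \emph{algebraic} singularities, that is, those
defined by algebraic power series. Their proof uses approximation theorems
specific to algebraic series; for convergent series, approximation with nested
unknowns is false \cite{Gab71}. Granger and Schulze \cite{GS09} linearized
formally the completely reducible part of the Lie algebra of logarithmic vector
fields of any hypersurface. They obtained convergence in the quasi-homogeneous
and algebraic cases. Morvan \cite{Mor24} showed that a singularity with a
contracting automorphism is quasi-homogeneous, which is again a case of positive
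weights.

Isolated singularities are algebraic, but non-isolated ones need not be
\cite{Whi65}. To our knowledge, the existence of a Levi subgroup for a general
germ has remained open since \cite{HM89}.

The same obstacle appears for Cartesian products. Ephraim \cite{Eph76} proved
that a reduced irreducible germ factors uniquely into indecomposable germs.
Hauser and M\"uller \cite{HM90} proved unique factorization for all formal germs
and for all algebraic germs, and the cancellation property for all analytic
germs. Unique factorization for all analytic germs would follow if one knew that
the completion of an indecomposable germ is indecomposable.

We solve both problems.

\subsection{Main result}

\begin{theorem}\label{main}
Let $X$ be any germ of complex analytic space.
\begin{enumerate}
\item The group $\Aut X$ has a Levi subgroup $G$. It acts linearly in a suitable
embedding of $X$ into its Zariski tangent space, and it contains a conjugate of
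every reductive subgroup of $\Aut X$.
\item Every rational action of a reductive group on $\widehat X$ is conjugate to
an action on $X$, by an automorphism of $\widehat X$ tangent to the identity.
\end{enumerate}
\end{theorem}

We prove a more general, embedded statement. A {\bf datum} $\cD$ is a finite
family of pairs $(f_i,I_i)$, where $f_i\in\cO$ and $I_i$ is an ideal of $\cO$.
Its symmetry group is
$$
\Gamma=\{\varphi\in\Diff\ |\ \varphi^*(f_i+I_i)=f_i+I_i\ \text{ for all } i\}.
$$
The group $\widehat\Gamma$ of formal symmetries is defined in the same way. When
all $f_i=0$, we get the symmetries of a finite configuration of subspaces. When
all $I_i=0$, we get the right symmetries of an arbitrary map germ.

\begin{theorem}\label{embedded}
For every datum, $j^1\Gamma=j^1\widehat\Gamma$ is an algebraic subgroup of
$GL_n(\C)$. For every reductive algebraic subgroup $G$ of it, there exists
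$\Phi\in\Diff$, tangent to the identity, such that
$$
\Phi\circ g\circ\Phi^{-1}\in\Gamma\qquad\text{for all } g\in G.
$$
\end{theorem}

\subsection{Geometric consequences}

A germ, analytic or formal, is \emph{trivial} if it is a reduced point. It is
\emph{indecomposable} if it is non-trivial and is not a product of two
non-trivial germs of the same kind.

\begin{theorem}\label{product}
Let $X$ be any germ of complex analytic space.
\begin{enumerate}
\item If $\widehat X\cong Y\times Z$ for some formal germs $Y,Z$, then
$X\cong Y'\times Z'$ for some analytic germs with $\widehat{Y'}\cong Y$ and
$\widehat{Z'}\cong Z$.
\item If $X$ is non-trivial, it is a finite product of indecomposable germs, and
the factors are unique up to order and isomorphism.
\end{enumerate}
\end{theorem}

In the first point, $Y$ and $Z$ are not assumed to have convergent equations.
Showing that they do is the main part of the statement.

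Saito \cite{Sai71} proved that a function with an isolated critical point which
belongs to its Jacobian ideal is weighted homogeneous. The following extension
was obtained in \cite{HM89} for algebraic $f$.

\begin{corollary}\label{saito}
Let $f\in\m$ be non-zero. Then
$f\in\m\cdot(\partial f/\partial x_1,\dots,\partial f/\partial x_n)$ if and only
if there are holomorphic coordinates $y_1,\dots,y_n$ centered at the origin,
integers $w_1,\dots,w_n$ of arbitrary signs and an integer $w>0$ such that
$\sum_i w_iy_i\,\partial f/\partial y_i=wf$.
\end{corollary}

\subsection{Sketch of the proof}

Our scheme resembles the one that Stolovitch and Verstringe \cite{SV16} used to
normalize perturbations of nilpotent vector fields. They choose coordinates in
which the linear model, an $\mathfrak{sl}_2$-triple, is stable under adjunction
for the Fischer scalar product. Representation theory then diagonalizes the box
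operator $\square=dd^*$ of the cohomological operator $d$, and bounds its inverse
independently of the degree. Newton's method absorbs the remaining polynomial
losses. Here we average over a maximal compact subgroup $K$ of $G$,
acting unitarily, and write the average in their box notation. Averaging an almost homomorphism of a compact group is an idea
of Grove, Karcher and Ruh \cite{GKR74}. Newton schemes based on compact forms
also appear in the work of Conn \cite{Con84} and Zung \cite{Zun03} on Poisson
structures.

At each step we have a family of true symmetries $\varphi_g=(\id+e_g)\circ g$,
$g\in K$, where $e_g$ has size $\varepsilon$. The family is not an action. We show
that
\begin{equation}\label{split}
e_g=(du)_g+\xi_g+O(\varepsilon^2),\qquad u=\tfrac12\, d^*e,
\end{equation}
where the vector field $\xi_g$ is tangent to the datum. We remove $\xi_g$ by
composing $\varphi_g$ with a flow, and we remove $du$ by a change of coordinates.

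The new point in (\ref{split}) is that {\bf a symmetry at distance $\varepsilon$
from the identity differs from the identity by a tangent vector field, up to
$O(\varepsilon^2)$} (Lemma \ref{log}). We apply this to the defects
$\varphi_g\circ\varphi_h\circ\varphi_{(gh)^{-1}}$. The proof requires division by
an analytic matrix. The usual division theorems hold on special polydiscs, which
$K$ does not preserve, and passing from a ball to such a polydisc would cost a
fixed fraction of the radius at each step. We use instead a division estimate
with polynomial loss, which is uniform over all small pseudoconvex domains
(Proposition \ref{division}).

For Theorem \ref{product}, we encode a formal decomposition of $X$ by a formal
involution of $X\times X$ and apply Theorem \ref{main} to this involution.

\subsection{Convergence fails for differential structures}

It matters that the equations defining $\Gamma$ involve no derivative of
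$\varphi$. Consider Euler's vector field $x^2\partial_x+(y-x)\partial_y$ and the
series $\hat y=\sum_{k\ge1}(k-1)!\,x^k$. In the formal coordinates $x$ and
$z=y-\hat y(x)$, the field is $x^2\partial_x+z\partial_z$. It is therefore
preserved by the formal involution $z\mapsto-z$. No convergent involution with
the same linear part preserves it. Indeed, its curve of fixed points would be the
graph of a convergent solution of $x^2y'=y-x$, and the only formal solution is
$\hat y$.

\section{Background}

\subsection{Norms and scalar product}

Let $B_s$ be the open Euclidean ball of radius $s\le1$ centered at $0\in\C^n$. We
identify vector fields with maps to $\C^n$ and set $|v|_s=\sup_{B_s}|v|$, with
the operator norm for matrices. Let $\cH_s$ be the Hilbert space of square
integrable holomorphic vector fields on $B_s$ which have order $\ge2$ at the
origin. We write $\|\cdot\|_s$ for its norm. Monomials are orthogonal and
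$$
\int_{B_s}|x^\alpha|^2=\frac{\pi^ns^{2|\alpha|+2n}}{(|\alpha|+n)!}\,\alpha!\,.
$$
In each degree, the scalar product is thus a multiple of the Fischer product used
in \cite{SV16}. For a constant $c$ depending only on $n$, we have
\begin{equation}\label{norms}
\|v\|_s\le c\,|v|_s,\qquad |v|_{s-\delta}\le c\,\delta^{-n}\|v\|_s ,
\end{equation}
the second bound being the mean value inequality. We write $\exp(v)$ for the
time-one flow of $v$.

\begin{lemma}\label{compose}
Let $0<\delta<s$. Let $v_1,\dots,v_k$, with $k\le4$, be holomorphic vector fields
on $B_s$ such that $|v_i|_s\le\eta\le\delta/8$. Let $\chi_i$ be either $\id+v_i$
or $\exp(v_i)$. Then $\chi_1\circ\dots\circ\chi_k$ is defined on $B_{s-\delta}$,
all intermediate points and trajectories stay in $B_{s-\delta/2}$, and
$$
\Big|\chi_1\circ\dots\circ\chi_k-\id-\sum_iv_i\Big|_{s-\delta}\le32\,\eta^2/\delta .
$$
\end{lemma}

\begin{proof}
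A point $x\in B_{s-\delta}$ travels a total distance of at most
$4\eta\le\delta/2$. On $B_{s-\delta/2}$, Cauchy's inequality gives
$|Dv_i|\le2\eta/\delta$. The displacement due to $\chi_i$ is a value, or an
average of values, of $v_i$ at points within $4\eta$ of $x$. It differs from
$v_i(x)$ by at most $8\eta^2/\delta$.
\end{proof}

\subsection{Unitary representations and the box operator}\label{sec:box}

Let $K\subset U(n)$ be a compact group with Haar probability measure $dg$. It
acts on vector fields by $g\cdot v=g\circ v\circ g^{-1}$. This action preserves
$|\cdot|_s$ and is unitary on $\cH_s$. The {\bf cohomological operator}
$d:\cH_s\to L^2(K,\cH_s)$ and its adjoint are
$$
(du)_g=u-g\cdot u,\qquad d^*e=\int_K\big(e_g-g^{-1}\cdot e_g\big)\,dg .
$$
Let $\Av u=\int_Kg\cdot u\,dg$ be the orthogonal projection onto the invariant
fields. Then $d^*d=2(1-\Av)$. Hence the only non-zero eigenvalue of
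$\square=dd^*$ is $2$, in every degree. The solution $d^*\square^{-1}e$ of a
solvable equation $du=e$ is therefore $u=\frac12d^*e$. This formula makes sense
for any bounded Borel family $e$, and
\begin{equation}\label{box}
\big|\tfrac12d^*e\big|_s\le\sup_g|e_g|_s .
\end{equation}

\subsection{Jets of symmetries}\label{sec:jets}

We use two classical theorems.

\medskip\noindent
{\bf Artin's theorem} \cite{Art68}. A formal solution $y(x)$ of a system of
convergent equations $E(x,y)=0$ agrees, up to any prescribed order, with a
convergent solution. In particular, analytic germs with isomorphic completions
are isomorphic.

\medskip\noindent
{\bf Mostow's theorem} \cite{Mos56}. A complex linear algebraic group with
unipotent radical $N$ is a semi-direct product $G\ltimes N$ with $G$ reductive.
Each reductive algebraic subgroup is conjugate to a subgroup of $G$ by an element
of $N$.

\medskip
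Let $\cD$ be a datum. Fix finitely many generators of each of its ideals. For
each chosen generator $h$ of $I_i$, add the pair $(h,I_i)$ to $\cD$. This changes
neither $\Gamma$ nor $\widehat\Gamma$, and we assume from now on that it has been
done. Let $f=(f_1,\dots,f_q)$. Let $P$ be the block diagonal $q\times p$ matrix
whose $i$-th block is the row of chosen generators of $I_i$. An automorphism of a
Noetherian ring which maps an ideal into itself maps it onto itself. Therefore
$$
\Gamma=\{\varphi\in\Diff\ |\ f\circ\varphi-f\in P\,\cO^p\},
$$
and likewise for $\widehat\Gamma$. We set
$\cL=\{\xi\in\m\,\cO^n\ |\ Df\,\xi\in P\,\cO^p\}$. The next lemma is well known
(compare \cite{Mul86,GS09}).

\begin{lemma}\label{jets}
For $k\ge1$, the group $A_k:=j^k\Gamma$ equals $j^k\widehat\Gamma$. It is
algebraic, with Lie algebra $j^k\cL$. A germ $\varphi\in\Diff$ belongs to
$\Gamma$ if and only if $j^k\varphi\in A_k$ for all $k$.
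\end{lemma}

\begin{proof}
Let $E_l$ be the group of $l$-jets of diffeomorphisms which stabilize the images
of the affine spaces $f_i+I_i$ in $\cO/\m^{l+1}$. It is algebraic. Its Lie
algebra consists of the $l$-jets $\xi$ vanishing at $0$ such that
$\xi(f_i)\in I_i+\m^{l+1}$ for all $i$. For fixed $k$, the algebraic groups
$j^kE_l$, $l\ge k$, decrease. They are thus eventually equal to a group $A'_k$,
and the projections $A'_{k+1}\to A'_k$ are onto. Each element of $A'_k$ is
therefore the $k$-jet of a formal diffeomorphism all of whose jets lie in the
groups $E_l$. By Krull's intersection theorem, such a diffeomorphism belongs to
$\widehat\Gamma$. Artin's theorem, applied to $f(y)-f(x)=P(x)a$ with unknowns
$(y,a)$, gives an element of $\Gamma$ with the same $k$-jet. Hence
$A'_k\subset j^k\Gamma\subset j^k\widehat\Gamma\subset A'_k$.

The projections of the Lie algebras are also onto. The same argument with the
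system $Df(x)\xi=P(x)a$ shows that the Lie algebra of $A'_k$ is $j^k\cL$. The
last assertion is again Krull's theorem.
\end{proof}

\subsection{Division with bounds}

For an open set $\Omega\subset\C^n$, let $\Omega_\delta$ be the set of points at
distance $>\delta$ from $\C^n\setminus\Omega$. If $\Omega$ is pseudoconvex, so is
$\Omega_\delta$. Moreover $\Omega_{\delta+\delta'}\subset(\Omega_\delta)_{\delta'}$.

\begin{proposition}\label{division}
Let $T$ be a matrix with entries in $\cO$. There are a ball $U$ centered at $0$
and constants $C,M$ with the following property. Let $\Omega\subset U$ be
pseudoconvex, let $0<\delta\le1$, and let $v$ be a holomorphic column vector on
$\Omega$ such that $Tv$ is bounded. Then there is a holomorphic column vector $w$
on $\Omega_\delta$ such that
$$
Tw=Tv,\qquad \sup_{\Omega_\delta}|w|\le C\delta^{-M}\sup_\Omega|Tv| .
$$
\end{proposition}

The method, smooth division followed by $\db$-corrections along a resolution, is
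classical; compare \cite[\S7.6]{Hor90} for polynomial matrices. We give the proof
because we need constants independent of $\Omega$. It relies on three facts.
\begin{itemize}
\item[(a)] If $T$ is a real-analytic matrix on an open set $U'$, multiplication
by $T$ has closed range in the Fr\'echet space of smooth column vectors on $U'$
\cite[Ch.~VI, \S1]{Mal66}, \cite[Ch.~VI, \S1]{Tou72}.
\item[(b)] The ring of smooth germs at a point is flat over the ring of
real-analytic germs \cite[Cor.~VI.1.12]{Mal66}, hence over the ring of
holomorphic germs.
\item[(c)] On a pseudoconvex open subset of a fixed ball, each $\db$-closed $L^2$
form $\omega$ of type $(0,j+1)$ equals $\db y$ for some $y$ with
$\|y\|_{L^2}\le C\|\omega\|_{L^2}$, where $C$ depends only on the ball
\cite[Thm.~4.4.2]{Hor90}.
\end{itemize}

\begin{proof}
Let $|\cdot|_{k,\Omega}$ be the $C^k$ norm on $\Omega$. We prove the following
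statement by descending induction on $j=n,\dots,0$.

\smallskip
$(S_j)$ \emph{For each $T$ and each $k\ge0$ there are $U,l,C,M$ as follows. Let
$\Omega\subset U$ be pseudoconvex and $0<\delta\le1$. Let $v$ be a column of
smooth $(0,j)$-forms on $\Omega$ with $\db(Tv)=0$ and $|Tv|_{l,\Omega}<\infty$.
Then there is a smooth $\db$-closed $w$ on $\Omega_\delta$ such that $Tw=Tv$ and
$|w|_{k,\Omega_\delta}\le C\delta^{-M}|Tv|_{l,\Omega}$.}

\smallskip
By Oka's theorem, there is a holomorphic matrix $T'$ on a ball $U'$ whose columns
generate the sheaf $\ker T$ on $U'$. If $j<n$, apply $(S_{j+1})$ to $T'$ and
$k+2$, and call $l'$ the resulting order. If $j=n$, put $l'=0$. Let $U$ be a ball
which is relatively compact in $U'$ and, if $j<n$, contained in the ball given by
$(S_{j+1})$. Put $k'=\max(k,l'+1)$. Below, $C$ and $M$ may change from line to
line but do not depend on $\Omega$, $\delta$ or $v$.

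Choose $\chi\in C_c^\infty(\Omega)$, equal to $1$ on $\Omega_{\delta/3}$, whose
derivatives of order $i$ are bounded by $C_i\delta^{-i}$. The form
$\chi Tv=T(\chi v)$, extended by zero, lies in the range of $T$ on $U'$. By (a)
and the open mapping theorem, there is a smooth $v'$ on $U'$ with
$$
Tv'=\chi Tv,\qquad
|v'|_{k',U}\le C|\chi Tv|_{l,U'}\le C\delta^{-l}|Tv|_{l,\Omega},
$$
where $l$ depends only on $T,U,U',k'$. If $j=n$, take $w=v'$.

Suppose $j<n$. On $\Omega_{\delta/3}$ we have $T\,\db v'=0$. By (b) and a
partition of unity, $\db v'=T'v_1$ on this set for some smooth $v_1$. Since
$\db(T'v_1)=0$, statement $(S_{j+1})$ gives a $\db$-closed $w_1$ on
$\Omega_{2\delta/3}$ with
$$
T'w_1=\db v',\qquad |w_1|_{k+2,\Omega_{2\delta/3}}\le C\delta^{-M}|v'|_{k',U}.
$$
Let $y$ be the solution of $\db y=w_1$ on $\Omega_{2\delta/3}$ of least $L^2$
norm. It exists and is bounded as in (c). It is orthogonal to $\db$-closed forms,
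so $\vartheta y=0$, where $\vartheta$ is the formal adjoint of $\db$. Hence
$(\vartheta\db+\db\vartheta)y=\vartheta w_1$. The operator on the left is a
constant multiple of the Laplacian, acting on coefficients. Thus $y$ is smooth,
and interior estimates on balls of radius $\delta/3$ give
$|y|_{k,\Omega_\delta}\le C\delta^{-M}|w_1|_{k+2,\Omega_{2\delta/3}}$.
The form $w=v'-T'y$ is $\db$-closed on $\Omega_\delta$, satisfies $Tw=Tv$ there,
and obeys the required bound. This proves $(S_j)$.

Finally, apply $(S_0)$ with $k=0$ to $\Omega_{\delta/2}$ and $\delta/2$, and
bound $|Tv|_{l,\Omega_{\delta/2}}$ by Cauchy's inequalities.
\end{proof}

\section{The lifting procedure: one Newton step}\label{sec:newton}

We fix a datum $\cD$, with $f$ and $P$ as in Section \ref{sec:jets}, and a compact
group $K\subset U(n)$. To keep track of vanishing at the origin, we append the
pairs $(x_i,\m^2)$, $1\le i\le n$, with the quadratic monomials as generators of
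$\m^2$. This gives a longer vector $\tilde f=(f,x)$ and a larger matrix
$\tilde P$, which will be used only in Lemma \ref{log}. We set
$$
T=(D\tilde f,\,-\tilde P).
$$
Let $U$ be the ball given by Proposition \ref{division} for $T$, shrunk so that
$\tilde f$ and $\tilde P$ are holomorphic and bounded on it. Fix $r_*\le1$ with
$B_{2r_*}\subset U$. The notation $a\lesssim b$ will mean $a\le C\delta^{-M}b$,
with constants $C,M$ that depend only on $\cD$ and these choices.

Let $r\le r_*$. A holomorphic map $\Psi:B_r\to\C^n$ is {\bf admissible} if
$\Psi(0)=0$, $D\Psi(0)=\id$ and $|D\Psi-\id|_r\le1/2$. Such a map is a
biholomorphism onto an open subset of $U$. The image of a ball of center $x$ and
radius $t$ contains the ball of center $\Psi(x)$ and radius $t/2$. Hence
\begin{equation}\label{image}
\Psi(B_{s-\delta})\subset\big(\Psi(B_s)\big)_{\delta/2},\qquad 0<\delta<s\le r .
\end{equation}
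Given $\Psi$, let $F=f\circ\Psi$, and let $\cM$ be the sheaf on $B_r$ generated
by the columns of $P\circ\Psi$. Let $V\subset B_r$ be open. A holomorphic map
$\varphi:V\to B_r$ is {\bf compatible} if $F\circ\varphi-F$ is a section of $\cM$
over $V$. A holomorphic vector field $\xi$ on $V$ is {\bf tangent} if $DF\,\xi$
is a section of $\cM$ over $V$.

\begin{definition}
An approximate action of size $\varepsilon$ on $B_r$ is a pair $(\Psi,e)$, where
$\Psi$ is admissible on $B_r$ and $e:K\to\cH_r$ is a Borel map, such that for
every $g\in K$:
\begin{enumerate}
\item $|e_g|_r\le\varepsilon$;
\item the map $\varphi_g=(\id+e_g)\circ g$ is compatible on
$\varphi_g^{-1}(B_r)$.
\end{enumerate}
\end{definition}

The second condition implies that the germ of $\Psi\circ\varphi_g\circ\Psi^{-1}$
at $0$ belongs to $\Gamma$. The goal of this section is the following
proposition.

\begin{proposition}\label{step}
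There are a constant $C_1\ge32$ and an integer $M_1\ge1$, depending only on
$\cD$, with the following property. Let $(\Psi,e)$ be an approximate action of
size $\varepsilon$ on $B_r$. Let $0<\delta\le r/10$ and
$\theta=C_1\delta^{-M_1}\varepsilon$. Assume that
$|D\Psi-\id|_r+2\theta\le1/2$. Then there is an approximate action $(\Psi',e')$
of size $\theta\varepsilon$ on $B_{r-5\delta}$ such that
$$
|\Psi'-\Psi|_{r-5\delta}\le2\theta,\qquad
|D\Psi'-\id|_{r-5\delta}\le|D\Psi-\id|_r+2\theta .
$$
\end{proposition}

\subsection{Symmetries close to the identity}

Let $\Psi$ be admissible on $B_r$. For $s\le r$, let $\cL_s\subset\cH_s$ be the
subspace of tangent fields.

\begin{lemma}\label{stable}
Compositions of compatible maps, and time-one flows of tangent fields, are
compatible wherever they are defined. The subspace $\cL_s$ is closed in $\cH_s$.
\end{lemma}

\begin{proof}
Each chosen generator $h$ of $I_i$ occurs in the datum as a pair $(h,I_i)$.
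Consequently, composition with a compatible map sends local sections of $\cM$ to
local sections of $\cM$, and so does differentiation along a tangent field. The
assertion on compositions follows from
$$
F\circ\varphi\circ\psi-F=(F\circ\varphi-F)\circ\psi+(F\circ\psi-F).
$$
By Krull's theorem, a germ at $x$ belongs to the stalk $\cM_x$ if and only if,
for every $k$, its $k$-jet at $x$ lies in the finite dimensional space $J_k$ of
$k$-jets of elements of $\cM_x$. This condition is closed, so $\cL_s$ is closed.

Let $\xi$ be tangent, and suppose that the trajectory of $x$ exists for
$0\le t\le1$. The $k$-jet at $x$ of $F\circ\exp(t\xi)-F$ is a real-analytic
function of $t\in[0,1]$. It vanishes at $t=0$, and its derivatives there are the
jets of the sections $\xi^i(F)$, $i\ge1$, of $\cM$. It therefore lies in $J_k$
for $t=1$.
\end{proof}

Let $\Pi_s$ be the orthogonal projection of $\cH_s$ onto $\cL_s$.

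\begin{lemma}\label{log}
Let $0<2\delta<s\le r$. Let $w\in\cH_s$ satisfy $|w|_s\le\eta$, where
$0<\eta\le\delta$, and assume that $\id+w$ is compatible on $B_{s-\delta}$. Then
$$
\|(1-\Pi_{s-2\delta})\,w\|_{s-2\delta}\lesssim\eta^2 .
$$
\end{lemma}

\begin{proof}
Let $\tilde F=\tilde f\circ\Psi=(F,\Psi)$. The products $\Psi_i\Psi_j$ generate
the sheaf of functions of order $\ge2$ at the origin, and $\Psi\circ(\id+w)-\Psi$
has order $\ge2$. Together with compatibility and Cartan's Theorem B, this gives
a holomorphic column $a$ on $B_{s-\delta}$ with
$$
\tilde F\circ(\id+w)-\tilde F=(\tilde P\circ\Psi)\,a .
$$
No bound on $a$ will be needed. Put $v=(D\Psi\,w,\ a)$. Then
$$
(T\circ\Psi)\,v=D\tilde F\,w-\big(\tilde F\circ(\id+w)-\tilde F\big).
$$
For $x\in B_{s-\delta}$, the function $t\mapsto\tilde F(x+tw(x))$ is holomorphic
for $|t|\le\delta/\eta$ and bounded by $\sup_U|\tilde f|$. The Schwarz lemma,
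applied to its Taylor remainder, yields
$$
|(T\circ\Psi)\,v|_{s-\delta}\le3\sup_U|\tilde f|\ \eta^2/\delta^2 .
$$
Apply Proposition \ref{division} to $v\circ\Psi^{-1}$ on the pseudoconvex set
$\Psi(B_{s-\delta})$, with $\delta/2$ in place of $\delta$. By (\ref{image}), we
get a holomorphic column $v'$ on $B_{s-2\delta}$ with
$$
(T\circ\Psi)\,v'=(T\circ\Psi)\,v,\qquad |v'|_{s-2\delta}\lesssim\eta^2 .
$$
Write $v'=(D\Psi\,w',\ a')$. Since $|(D\Psi)^{-1}|_r\le2$, we have
$|w'|_{s-2\delta}\lesssim\eta^2$. The bounded field $\xi=w-w'$ satisfies
$D\tilde F\,\xi=(\tilde P\circ\Psi)(a-a')$. The first $q$ rows of this identity
say that $\xi$ is tangent. The last $n$ rows say that it has order $\ge2$. Thus
$\xi\in\cL_{s-2\delta}$, and $\|w-\xi\|_{s-2\delta}\lesssim\eta^2$ by
(\ref{norms}).
\end{proof}

\subsection{The cohomological equation modulo tangent fields}

\begin{lemma}\label{cohom}
Let $(\Psi,e)$ be an approximate action of size $\varepsilon$ on $B_r$. Let
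$0<\delta\le r/10$ and $\varepsilon\le\delta/8$. Then $u=\frac12d^*e$ satisfies
$|u|_r\le\varepsilon$ and, for every $g\in K$,
$$
\big\|(1-\Pi_{r-3\delta})\big(e_g-(du)_g\big)\big\|_{r-3\delta}
\lesssim\varepsilon^2 .
$$
\end{lemma}

\begin{proof}
The first bound is (\ref{box}). For vector fields $a,b$ depending on elements of
$K$, write $a\equiv b$ if
$\|(1-\Pi_{r-3\delta})(a-b)\|_{r-3\delta}\lesssim\varepsilon^2$ for all values of
these elements. Such relations can be added and integrated over $K$. We shall
never let $K$ act on them, since $\cL_{r-3\delta}$ need not be invariant.

For $g,h\in K$ we have
$$
\varphi_g\circ\varphi_h\circ\varphi_{(gh)^{-1}}
=(\id+e_g)\circ(\id+g\cdot e_h)\circ(\id+gh\cdot e_{(gh)^{-1}}).
$$
By Lemmas \ref{compose} and \ref{stable}, this map is defined and compatible on
$B_{r-\delta}$. It has the form $\id+w$, where $w$ has order $\ge2$ and
$|w|_{r-\delta}\le3\varepsilon$. Moreover $w$ differs from the sum of the three
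fields by at most $32\varepsilon^2/\delta$. Lemma \ref{log}, with $s=r-\delta$,
gives
\begin{equation}\label{three}
e_g+g\cdot e_h+gh\cdot e_{(gh)^{-1}}\equiv0 .
\end{equation}
The same argument for $\varphi_g\circ\varphi_{g^{-1}}$ gives
\begin{equation}\label{two}
e_g+g\cdot e_{g^{-1}}\equiv0 .
\end{equation}
Subtracting (\ref{two}), written for $gh$, from (\ref{three}), we obtain the
cocycle relation
\begin{equation}\label{cocycle}
e_{gh}\equiv e_g+g\cdot e_h .
\end{equation}
Put $u_1=\int_Ke_h\,dh$ and $u_2=\int_Kh^{-1}\cdot e_h\,dh$, so that
$2u=u_1-u_2$. We integrate three relations: (\ref{cocycle}) in $h$; then
(\ref{cocycle}) in $h$ after replacing $g$ by $gh^{-1}$; then (\ref{two}) in $g$.
By invariance of the Haar measure, the results are
$$
e_g\equiv u_1-g\cdot u_1,\qquad e_g\equiv u_1+g\cdot u_2,\qquad u_1+u_2\equiv0 .
$$
The first two give $e_g\equiv u_1-g\cdot u$, and the third gives $u_1\equiv u$.
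\end{proof}

\subsection{The new approximate action}

\begin{proof}[Proof of Proposition \ref{step}]
The hypotheses give $\theta\le1$ and $\varepsilon\le\delta/32$. Let $u$ be as in
Lemma \ref{cohom} and set
$$
\xi_g=\Pi_{r-3\delta}\big(e_g-u+g\cdot u\big)\in\cL_{r-3\delta}.
$$
This is a Borel function of $g$. By Lemma \ref{cohom} and (\ref{norms}), there
are a constant $C_2$ and an integer $M_1\ge1$, depending only on $\cD$, such that
\begin{equation}\label{error}
|e_g-u+g\cdot u-\xi_g|_{r-4\delta}\le C_2\delta^{-M_1}\varepsilon^2 .
\end{equation}
We take $C_1=C_2+512$. The right hand side of (\ref{error}) is then at most
$\varepsilon$, so $|\xi_g|_{r-4\delta}\le4\varepsilon\le\delta/8$. Define
$$
\Psi'=\Psi\circ\exp(u),\qquad \psi_g=\exp(-\xi_g)\circ\varphi_g,\qquad
\varphi'_g=\exp(-u)\circ\psi_g\circ\exp(u).
$$
Then $\varphi'_g=(\id+e'_g)\circ g$, where
$$
\id+e'_g=\exp(-u)\circ\exp(-\xi_g)\circ(\id+e_g)\circ\exp(g\cdot u).
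$$
By Lemma \ref{compose}, with $s=r-4\delta$ and $\eta=4\varepsilon$, the field
$e'_g$ is defined on $B_{r-5\delta}$. It has order $\ge2$ and is Borel in $g$.
The same lemma and (\ref{error}) give
$$
|e'_g|_{r-5\delta}\le C_2\delta^{-M_1}\varepsilon^2+512\,\varepsilon^2/\delta
\le\theta\varepsilon .
$$

We have $|\exp(u)-\id|_{r-\delta}\le\varepsilon$, hence
$|D\exp(u)-\id|_{r-2\delta}\le\varepsilon/\delta\le\theta$. Since
$|D\Psi|_r\le3/2$, the two bounds on $\Psi'$ follow. In particular $\Psi'$ is
admissible on $B_{r-5\delta}$.

It remains to check compatibility. The function and the sheaf attached to $\Psi'$
are $F'=F\circ\exp(u)$ and $\cM'=\exp(u)^*\cM$. By Lemma \ref{stable}, $\psi_g$
is compatible with respect to $\Psi$. Hence
$$
F'\circ\varphi'_g-F'=(F\circ\psi_g-F)\circ\exp(u)
$$
is a section of $\cM'$.
\end{proof}

\section{Iteration and convergence}

We now prove Theorem \ref{embedded}. Its first assertion is part of Lemma
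\ref{jets}. Let $G\subset A_1$ be reductive and let $K$ be a maximal compact
subgroup of $G$. It is Zariski dense in $G$. After a linear change of
coordinates, we may assume that $K\subset U(n)$. We then fix $r_*$, $C_1$ and
$M_1$ as in Section \ref{sec:newton}.

Shrinking the ball is not enough to start the iteration, because of the factor
$\delta^{-M_1}$. We first solve the problem up to a high order. This does not
affect $C_1$ and $M_1$, which are the same for all admissible maps.

\begin{lemma}\label{start}
For each $l\ge1$ there is a constant $C_0$ such that, for every small enough
$r>0$, there is an approximate action $(\Psi_0,e)$ of size $C_0r^{l+1}$ on $B_r$
with $|D\Psi_0-\id|_r\le1/4$.
\end{lemma}

\begin{proof}
The map $A_l\to A_1$ is onto and has unipotent kernel. Mostow's theorem, applied
to the preimage of $G$, gives an algebraic homomorphism $\sigma:G\to A_l$ with
$j^1\sigma(g)=g$. The $l$-jet $\beta=\int_Kg^{-1}\circ\sigma(g)\,dg$ is tangent
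to the identity and satisfies $\beta\circ\sigma(h)=h\circ\beta$ for $h\in K$.
Let $\Psi_0$ be a polynomial map with $l$-jet $\beta^{-1}$. It is admissible on
some ball. The group $\Gamma_0=\Psi_0^{-1}\Gamma\Psi_0$ is the symmetry group of
the datum $\Psi_0^*\cD$, and $j^l\Gamma_0$ contains the linear group $K$.

Choose a basis $L_1,\dots,L_m$ of the Lie algebra of $K$, seen as linear vector
fields, and an element $g_\nu$ in each of the finitely many components of $K$. By
Lemma \ref{jets} for $\Psi_0^*\cD$, there are tangent fields $X_i$ and compatible
maps $\gamma_\nu$ near $0$ with $j^lX_i=L_i$ and $j^l\gamma_\nu=g_\nu$. Each
$g\in K$ can be written as $g_\nu\exp(\sum t_iL_i)$, with $t$ in a fixed compact
subset of $\mathbb R^m$. A continuous surjection between compact metric spaces
has a Borel section, so we can take $(\nu,t)$ to be a Borel function of $g$. Set
$$
\varphi_g=\gamma_\nu\circ\exp\Big(\sum t_iX_i\Big).
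$$
The $X_i$ vanish at $0$, so these maps are defined and uniformly bounded on a
ball independent of $g$. They are compatible there by Lemma \ref{stable}, and
$j^l\varphi_g=g$. The Schwarz lemma gives
$|\varphi_g\circ g^{-1}-\id|_r\le C_0r^{l+1}$ for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedded}]
Apply Lemma \ref{start} with $l=M_1$. For small $r$ and $k\ge0$, set
$$
R_k=\frac r2\,(1+2^{-k}),\qquad\delta_k=\frac{r}{20}\,2^{-k}.
$$
Then $R_0=r$, $R_{k+1}=R_k-5\delta_k$ and $\delta_k\le R_k/10$. Define
$$
\varepsilon_0=C_0r^{M_1+1},\qquad\theta_k=C_1\delta_k^{-M_1}\varepsilon_k,\qquad
\varepsilon_{k+1}=\theta_k\varepsilon_k .
$$
We have $\theta_0=20^{M_1}C_0C_1r$ and $\theta_{k+1}=2^{M_1}\theta_k^2$. Fix $r$
so small that $\theta_0\le2^{-M_1-4}$. By induction $\theta_{k+1}\le\theta_k/2$,
so that $\sum_k2\theta_k\le1/8$ and $\varepsilon_k\to0$.

Proposition \ref{step} can therefore be applied indefinitely. It yields
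approximate actions $(\Psi_k,e^{(k)})$ of size $\varepsilon_k$ on $B_{R_k}$, with
$$
|D\Psi_k-\id|_{R_k}\le\frac14+\sum_{i<k}2\theta_i,\qquad
|\Psi_{k+1}-\Psi_k|_{r/2}\le2\theta_k .
$$
The maps $\Psi_k$ converge uniformly on $B_{r/2}$ to a holomorphic map $\Phi$
tangent to the identity.

Let $g\in K$. The germs $\Psi_k\circ(\id+e^{(k)}_g)\circ g\circ\Psi_k^{-1}$
belong to $\Gamma$, and their jets of each order converge to those of
$\Phi\circ g\circ\Phi^{-1}$. The groups $A_i$ are closed, so
$j^i(\Phi\circ g\circ\Phi^{-1})\in A_i$ for all $i$. These conditions are
algebraic in $g$. They hold on $K$, hence on $G$. The last assertion of Lemma
\ref{jets} ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\cO_X=\cO/I$ with $I\subset\m^2$, and take the datum $(0,I)$. Each
automorphism of $X$, respectively $\widehat X$, is induced by an element of
$\Gamma$, respectively $\widehat\Gamma$, with the same linear part. Thus
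$j^1\Aut X=j^1\Aut\widehat X=A_1$.

1. Apply Theorem \ref{embedded} to a Levi subgroup $G_1$ of $A_1$. The group
$G=\Phi G_1\Phi^{-1}$ acts on $X$ rationally, with linear part $G_1$. It is a
Levi subgroup of $\Aut X$, and it is linear in the embedding $\Phi^{-1}|_X$. Let
$H$ be a reductive subgroup of $\Aut X$. By Mostow's theorem, $j^1H$ is conjugate
in $A_1$ to a subgroup $H_1$ of $G_1$. By M\"uller's theorem, recalled in the
introduction, $H$ is conjugate in $\Aut X$ to $\Phi H_1\Phi^{-1}\subset G$.

2. Let $\rho$ be a rational action of a reductive group $H$ on $\widehat X$.
Theorem \ref{embedded}, applied to the reductive group $j^1\rho(H)$, gives a
convergent action $\rho'(h)=\Phi\circ j^1\rho(h)\circ\Phi^{-1}$ with the same
linear part. Let $\bar A_k$ be the group of $k$-jets of automorphisms of
$\widehat X$. It is algebraic, being the image of $A_k$. For $k\ge1$, the kernel
$N_k$ of $\bar A_{k+1}\to\bar A_k$ is unipotent.

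Suppose that $\rho$ and $\rho'$ agree in $\bar A_k$, with common image $H_k$.
Their images in $\bar A_{k+1}$ are reductive, so they meet $N_k$ trivially and
project isomorphically onto $H_k$. They are thus two Levi subgroups of the
preimage of $H_k$, whose unipotent radical is $N_k$. By Mostow's theorem, an
element of $N_k$ conjugates the first to the second. This conjugation does not
change projections to $H_k$, so it sends $\rho(h)$ to $\rho'(h)$ in
$\bar A_{k+1}$ for each $h$. Lift this element to $\Aut\widehat X$, conjugate
$\rho$ by the lift, and continue. The $k$-th lift has trivial $k$-jet, so the
product of the lifts converges formally to the required conjugacy.
\end{proof}

\section{Products and weighted homogeneous functions}

\begin{proof}[Proof of Theorem \ref{product}]
1. Identify $\widehat X$ with $Y\times Z$. The completion of $X\times X$ carries
the involution
$$
\hat\tau(y,z,y',z')=(y,z',y',z).
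$$
Its fixed subspace is defined by $z=z'$. It is the image of the embedding
$$
\iota:\widehat X\times Y\to\widehat X\times\widehat X,\qquad
\iota(y,z,y')=(y,z,y',z).
$$
By Theorem \ref{main} for $X\times X$, there is a formal automorphism $\alpha$,
tangent to the identity, such that $\tau=\alpha\circ\hat\tau\circ\alpha^{-1}$ is
convergent. Let $W\subset X\times X$ be the fixed subspace of $\tau$, whose ideal
is generated by the functions $\tau^*h-h$. It is an analytic germ, and
$\alpha\circ\iota$ is an isomorphism from $\widehat X\times Y$ onto $\widehat W$.

Let $\pi:W\to X$ be the first projection, and let $Y'=\pi^{-1}(0)$ be its fiber,
with its possibly non-reduced structure. The morphism
$\kappa=\pi\circ\alpha\circ\iota:\widehat X\times Y\to\widehat X$ has the same
linear part as the projection. Hence $(\kappa,\mathrm{pr}_Y)$ is an endomorphism
of $\widehat X\times Y$ whose linear part is the identity. The corresponding
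endomorphism of the complete local ring is surjective. It is then bijective,
because the ring is Noetherian. So $(\kappa,\mathrm{pr}_Y)$ is an automorphism,
and it maps $\kappa^{-1}(0)$ isomorphically onto $\{0\}\times Y$. Therefore
$$
\widehat{Y'}\cong\kappa^{-1}(0)\cong Y .
$$
Exchanging the roles of the factors, we find an analytic germ $Z'$ with
$\widehat{Z'}\cong Z$. The analytic germs $X$ and $Y'\times Z'$ have isomorphic
completions, so they are isomorphic by Artin's theorem.

2. The embedding dimension is additive under products and is positive for
non-trivial germs. This gives the existence of a decomposition. By the first
point, the completion of an indecomposable analytic germ is an indecomposable
formal germ. By \cite[Theorem 2]{HM90}, the indecomposable factors of a
non-trivial formal germ are unique up to order and isomorphism. The factors of
two decompositions of $X$ can thus be matched so that their completions are
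isomorphic. By Artin's theorem, matched factors are isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{saito}]
The ideal $\m\cdot(\partial f/\partial x_1,\dots,\partial f/\partial x_n)$ does
not depend on the coordinates, so it contains $f$ whenever the stated coordinates
exist. Conversely, let $\xi$ be a vector field vanishing at $0$ with $\xi(f)=f$.
Consider the datum $(0,f\cO)$, and let $f_0$ be the non-zero homogeneous part of
$f$ of lowest degree. Each $g\in A_1$ satisfies $f_0\circ g=\chi(g)f_0$, where
$\chi$ is an algebraic character of $A_1$. We have $\xi\in\cL$ and
$(j^1\xi)(f_0)=f_0$. By Lemma \ref{jets}, the differential of $\chi$ is non-zero.

Characters are trivial on unipotent groups. Hence $\chi$ is non-trivial on a
maximal torus of $A_1$, and there is a one-parameter subgroup
$\lambda:\C^*\to A_1$ with $\chi(\lambda(t))=t^w$ for some integer $w>0$. By
Theorem \ref{embedded}, after a change of coordinates tangent to the identity,
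the linear group $\lambda(\C^*)$ preserves $f\cO$. This change does not affect
$f_0$. The average
$$
f'=\frac1{2\pi i}\int_{|t|=1}t^{-w}\,f\circ\lambda(t)\,\frac{dt}{t}
$$
is convergent and satisfies $f'\circ\lambda(t)=t^wf'$. It belongs to $f\cO$ by
Krull's theorem, and its part of lowest degree is $f_0$. So $f=vf'$ for a unit
$v$ with $v(0)=1$, and
$$
f(x)=f'\big(\lambda(v(x)^{1/w})\,x\big).
$$
The map $x\mapsto\lambda(v(x)^{1/w})\,x$ is a biholomorphism tangent to the
identity. Composing it with a linear map which diagonalizes $\lambda$ gives the
required coordinates, the integers $w_i$ being the weights of $\lambda$.
\end{proof}

\end{document}
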